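\documentclass[12pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\def\RR{\mathbb R}\def\TT{\mathbb T}\def\An{\mathbb A}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\cX{\mathcal X}
\let\eps\varepsilon \let\pa\partial \let\vphi\varphi
\def\hm{\widehat\mu}\def\tg{\widetilde\gamma}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\title{Arnold diffusion in magnetic mirrors from variational averaging:\\ drift of the magnetic moment and particle loss}
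\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arnold proved in 1963 that the magnetic moment of a charged particle in an axially symmetric mirror trap is a perpetual adiabatic invariant. We prove that this is false for a generic mirror trap. For \emph{every} sufficiently small gyro-radius there are trajectories along which the magnetic moment changes by an amount independent of the gyro-radius. The result holds for smooth fields, for real-analytic fields and for vacuum fields. We also construct vacuum traps, arbitrarily close to a symmetric one, that lose particles starting at a fixed distance from the loss cone. The proof uses variational averaging to reduce the motion to three exact symplectic maps of an annulus. A barrier to diffusion is shown to force relations between the actions of closed chains of trajectories, and these relations are destroyed by adding gradients of harmonic polynomials to the field.
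\end{abstract}

\bigskip
{\bf AMS subject classification:} 37J40, 70H11, 34C29, 78A35.

\section{Introduction}

A mirror trap confines a charged particle between two regions of strong magnetic field. In dimensionless form the motion is governed by
\be\label{Newton}
 \dot x=v\,,\qquad\quad \dot v=\frac1\eps\,v\times B(x)\,,\qquad\quad |v|=1\,,
\ee
where $\eps\ll1$ measures the gyro-radius. Confinement rests on the approximate conservation of the magnetic moment
\be\label{def:mu}
 \mu=\frac{1-u^2}{2|B|}\,,\qquad\quad u=v\cdot b\,,\qquad\quad b=\frac{B}{|B|}\,,
\ee
because a particle cannot enter the region $|B|>1/(2\mu)$. The question of how long this protection lasts is known as Budker's problem \cite{Chirikov1960}. Three levels of stability have been established:
\begin{enumerate}
 \item a corrected magnetic moment is conserved to all orders in $\eps$ \cite{Kruskal,Littlejohn,Possanner};
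 \item in analytic fields $\mu$ is almost constant for exponentially long times \cite{Neishtadt,BenettinSempio};
 \item in axially symmetric traps, under a nondegeneracy condition, $\mu$ is a \emph{perpetual} adiabatic invariant: its variation over all times tends to zero with $\eps$ \cite{Arnold1963}. See \cite{Braun} for the dipole.
\end{enumerate}
The third result uses the symmetry to remove one degree of freedom, so that KAM tori divide the energy level. Without symmetry they do not. Since the work of Arnold \cite{Arnold1963,Arnold1964} and Chirikov \cite{Chirikov1979} it has been expected that perpetual invariance is then lost through Arnold diffusion. We know of no proof of this, even for a single field without zeros. In this work we prove it for generic fields. We establish:
\begin{itemize}
 \item drift of $\mu$ across any interval that satisfies two explicit nondegeneracy conditions, for a generic field and all small $\eps$ (Theorem~\ref{thm:drift});
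 \item failure of perpetual adiabatic invariance for a generic mirror field (Theorem~\ref{thm:generic});
 \item loss of adiabatically confined particles from almost symmetric traps (Theorem~\ref{thm:loss}).
\end{itemize}

Our starting point is variational averaging (VA) in the form given by Possanner \cite{Possanner}, following Littlejohn \cite{Littlejohn}. The gyro-angle is removed from the Lagrangian by transformations that are polynomial in $\eps$, and as many terms as possible are moved from the Lagrangian into the transformation. We use this idea with a remainder that is small together with many derivatives. Because VA acts on the Lagrangian, the reduced maps come with action functions, and these actions are the main tool of our genericity argument.

Let us recall the closest mathematical results. Dragt and Finn \cite{DragtFinn} discuss divergence of the magnetic moment series in the dipole, which is compatible with perpetual invariance. Diffusion in a perturbed dipole is studied numerically in \cite{Warren}. Luque and Peralta-Salas \cite{Luque} prove Arnold diffusion in ABC fields close to an integrable field. Their small parameter is not the gyro-radius, and the drifting quantities are canonical momenta. The invariant manifold of marginally trapped guiding centers, and the splitting of its separatrices by the longitudinal invariant, are due to Burby, MacKay and Naik \cite{BMN}. In their model $\mu$ is a constant parameter.

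Scattering maps and their primitives were developed by Delshams, de la Llave and Seara \cite{DLS}. The principle that drift is obstructed only by common invariant curves is due to Moeckel \cite{Moeckel} and Le Calvez \cite{LeCalvez}, and in the setting of normal hyperbolicity to Gelfreich and Turaev \cite{GT}; see also \cite{GLS}. Our Proposition~\ref{prop:alt} is a version of that principle. Generic diffusion in analytic classes is proved in \cite{GT,ClarkeTuraev,ChenLlave} for symplectic maps, billiards and a priori unstable systems. These theorems do not apply to \eqref{Newton}. Here only the field may be varied, one field has to serve for a continuum of values of $\eps$, and a vacuum field admits no localized perturbation. The new ingredient is Proposition~\ref{prop:nocurve}, which deals with all three restrictions. It combines H\"older's theorem on free actions with Amp\`ere's law and needs no estimate of the extremely small change of $\mu$ in one bounce.

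The article is organized as follows. Section~\ref{sec:prelim} fixes the setting and states the results that we quote. The main results are collected in section~\ref{sec:results}. In section~\ref{sec:traps} we verify the nondegeneracy conditions and construct the leaking trap. The longer proofs are in section~\ref{sec:proofs}, and section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and variational formulation}

We write $\TT=\RR/2\pi\mathbb Z$ and identify a vector field $A$ with the one-form $A\cdot dx$. If $B=\curl A$, the trajectories of \eqref{Newton} are the curves on the energy level $|v|=1$ that are tangent to the kernel of $d\gamma$, where
\be\label{def:gamma}
 \gamma=A+\eps\,v\cdot dx
\ee
is the Lagrangian, written as a one-form. Two Lagrangians are equivalent, $\gamma\sim\gamma'$, if their difference is exact. They then assign the same action to every closed loop. The symbols $O(\cdot)$ and $o(1)$ refer to $\eps\to0$ unless stated otherwise.

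\begin{definition}({\bf Class of fields}.)
Let $\Omega\subset\RR^3$ be open. A class of fields is a Fr\'echet space $\cX$ of divergence-free fields on $\Omega$ that is continuously embedded in $C^\infty(\Omega)$ and contains $\nabla H$ for every harmonic polynomial $H$. A property is \emph{generic} in an open subset of $\cX$ if it holds outside a meagre set.
\end{definition}

Examples are all smooth divergence-free fields and, for bounded $\Omega$, those with a bounded holomorphic extension to a fixed bounded complex neighborhood. The vacuum fields ($\curl B=0$) in either space also form a class. We fix a class $\cX$ from now on.

\subsection{Mirror cells}

Where $B\ne0$, let $\pa_s=b\cdot\nabla$. The local maxima of $|B|$ along field lines form the surface
$$
 \Sigma=\{\pa_s|B|=0\,,\ \pa_s^2|B|<0\}\,,
$$
which is transverse to $B$. For $y\in\Sigma$ we put $h(y)=|B(y)|$ and $m(y)=1/(2h(y))$. Let $x(y,s)$ be the field line through $y$, parametrized by arc length. We say that $y$ \emph{has a well} if there is $\ell(y)>0$ such that $0<|B(x(y,s))|<h(y)$ for $0<s<\ell(y)$, while $|B|=h(y)$ and $\pa_s|B|>0$ at $s=\ell(y)$. The \emph{segment} of $y$ is the arc $0\le s\le\ell(y)$. Its longitudinal action
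\be\label{def:J}
 J(y)=2\int_0^{\ell(y)}\sqrt{U(y,s)}\,ds\,,\qquad\quad U(y,s)=1-\frac{|B(x(y,s))|}{h(y)}\,,
\ee
is smooth in $y$, since $U$ has a nondegenerate double zero at $s=0$ and a simple zero at $s=\ell$. Wells on the side $s<0$ reduce to this case by reversing $B$ and time.

\begin{definition}\label{def:cell}({\bf Cell}.)
Let $K\subset\Sigma$ be a compact annulus on which $m$ is a submersion onto $I=[\mu_-,\mu_+]$, with circles $C_\mu$ as fibers. Suppose that the points of $K$ have wells with pairwise disjoint segments. The union $\cC$ of these segments is a \emph{cell over $I$}. Let $\Phi(\mu)=\oint_{C_\mu}A$. The cell is \emph{nondegenerate} if
\begin{enumerate}[(i)]
 \item $\Phi''\neq0$ on $I$;
 \item $J|_{C_\mu}$ has two distinct nondegenerate critical points $y_1(\mu)$, $y_2(\mu)$ depending smoothly on $\mu\in I$.
\end{enumerate}
\end{definition}

A cell retracts to a circle, so a potential $A$ and a frame $(e_1,e_2,b)$ exist near it. Nondegenerate cells persist under small changes of $B$ and of $I$. Condition (ii) fails in axial symmetry, where $J$ is constant on $C_\mu$.

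\begin{definition}({\bf Mirror field}.)
A \emph{throat} is a nondegenerate local minimum $x_0\in\Sigma$ of $h$ that has a well. A \emph{mirror field} is a field with a throat.
\end{definition}

Mirror fields form an open subset of $\cX$. The weaker end of a two-coil machine with unequal mirrors is the standard example of a throat.

\subsection{Quoted results}

Besides Sard's theorem and Poincar\'e recurrence we use the following.

\begin{enumerate}[(R1)]
\item \emph{Normal hyperbolicity} \cite{Fenichel,HPS}. Let $\cN_0$ be a closed normally hyperbolic invariant manifold of a smooth vector field, along which the derivative of the flow grows at most polynomially. For every $n$ there is $k$ with the following property. Each sufficiently $C^k$-close field has a locally unique invariant manifold $\cN$, local stable and unstable manifolds $W^s$, $W^u$, and invariant fibrations $\pi^{s,u}:W^{s,u}\to\cN$. These are $C^n$ and depend continuously on the field in the $C^n$ topology. In a $C^k$ family they are jointly $C^n$ in the parameters, with bounds determined by those of the family. For some $c>0$ the stable fibers contract like $e^{-ct}$, while derivatives of the flow along $W^s$, including derivatives in the parameters, are $O(e^{ct/2})$. The same holds for $W^u$ in backward time.

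\item \emph{Moser's twist theorem} \cite{Herman}. Let $\omega\in\RR$ and let $\kappa$ range over a compact subset of $\RR\setminus\{0\}$. Suppose that an embedding of $\TT\times[-1,1]$ is $C^{10}$-close to $(\alpha,z)\mapsto(\alpha+\omega+\kappa z,z)$, and that every essential curve meets its image. Then it has an invariant essential curve. The required closeness is uniform in $\omega$ and $\kappa$.

\item \emph{Birkhoff's theorem} \cite{Herman}. Let $F$ be an area-preserving $C^1$ twist diffeomorphism of a closed annulus that preserves each boundary circle. Let $V$ be an invariant open half-open annulus containing one boundary circle, with $V=\operatorname{int}\overline V$ and $\overline V$ disjoint from the other circle. Then the frontier of $V$ is a Lipschitz graph.

\item \emph{H\"older's theorem} \cite{Ghys}. Suppose that a group acts on the line or the circle by orientation-preserving homeomorphisms, and that no nontrivial element has a fixed point. Then the group is abelian.

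\item \emph{Runge--Walsh theorem} \cite{Gardiner}. A function harmonic near a compact subset of $\RR^3$ with connected complement is a uniform limit of harmonic polynomials on that set.
\end{enumerate}

\section{Main results}\label{sec:results}

\subsection{Reduction to three maps of an annulus}

Write $v=u\,b+v_\perp c$, where $v_\perp=\sqrt{1-u^2}$ and $c=e_1\cos\theta-e_2\sin\theta$. We work over a compact region where $B\neq0$, and with $|u|$ bounded away from $1$.

\begin{prop}\label{prop:VA}({\bf Averaged Lagrangian}.)
For every $N\ge3$ there is a change of coordinates $\tau^\eps:(r,u,\alpha)\mapsto(x,u,\theta)$, composed of finitely many maps of the form $\mathrm{id}+\eps^jG_j$ with $j\geq1$, such that
\be\label{normal}
 (\tau^\eps)^*\gamma\sim A(r)+\eps\,u\,b(r)+\eps^2\,\hm(r,u,\eps)\,d\alpha+\eps^NR\,.
\ee
Here $\hm=\mu+O(\eps)$ is a polynomial in $\eps$, and the one-form $R$ is smooth in $(r,u,\alpha,\eps)$ down to $\eps=0$. Each $C^k$ norm of $G_j$, $\hm$ and $R$ is controlled by $\min|B|$ and finitely many derivatives of $B$. These objects are smooth in any parameters on which $B$ depends smoothly.
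\begin{proof}
See section~\ref{proof:VA}.
\end{proof}
\end{prop}

\begin{assumption}\label{ass}
The field $B_*\in\cX$ has a nondegenerate cell over $I$. Put $I_j=[\mu_--j\delta,\mu_++j\delta]$, where $\delta>0$ is so small that the cell extends to a nondegenerate cell over $I_7$. Let $\cV$ be a thin neighborhood of the extended cell, on which $(y,s)$ are coordinates.
\end{assumption}

Choose a smooth function $\chi$ that equals $1$ on $I_3$ and is supported in the interior of $I_4$. Let $\tg$ be the right-hand side of \eqref{normal} with $R$ replaced by $\chi(\hm)R$. The kernel of $d\tg$ defines a flow $\vphi^t$, whose time is normalized in \eqref{def:Z}. In the region
$$
 \cG=\{r\in\cV\,,\ \hm\in\operatorname{int}I_3\}
$$
its orbits are reparametrized trajectories of \eqref{Newton}.

\begin{prop}\label{prop:maps}({\bf Return map and scattering maps}.)
Under Assumption~\ref{ass}, fix $N$ sufficiently large. There are a $C^\infty$-neighborhood $\cO$ of $B_*$ in $\cX$ and $\eps_0>0$ such that the following holds for $B\in\cO$ and $0<\eps<\eps_0$.
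\begin{enumerate}[(a)]
 \item The flow has a normally hyperbolic invariant manifold $\cN$, close to $\{r\in\Sigma,\,u=0\}$, with coordinates $(\psi,\alpha,\hm)\in\TT^2\times I_5$. The annulus $\An=\{\psi=0\}$ is a global section of $\cN$, and $d\tg$ is an area form on it. The return map $F$ is an area-preserving twist map. It has an invariant essential curve within $o(1)$ of each circle $\hm=\mu_\pm\pm3\delta/2$.
 \item For $i=1,2$ and $p\in\An$ there is a path $e_i(p)$ from $p$ to a point $S_ip\in\An$. It consists of an orbit segment in $\cN$, an arc of an unstable fiber, a segment of a homoclinic orbit, an arc of a stable fiber and an orbit segment in $\cN$. Different pairs $(i,p)$ give different homoclinic orbits. Along each of them the unstable fibers are transverse to the stable manifold. The variation of $\hm$ along $e_i(p)$, and during one return to $\An$, is $o(1)$.
 \item $S_i$ is a diffeomorphism of $\An$ isotopic to the identity, and on $\An$
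 \be\label{exact}
  S_i^*\tg-\tg=d\sigma_i\,,\qquad\quad \sigma_i(p)=\int_{e_i(p)}\tg\,.
 \ee
 \item In a family $B+\lambda_1B_1+\lambda_2B_2$, these objects are $C^{15}$ in $(p,\eps,\lambda)$. Together with these derivatives they depend continuously on $B$.
\end{enumerate}
\begin{proof}
See section~\ref{proof:maps}.
\end{proof}
\end{prop}

\subsection{Barriers and their destruction}

A \emph{barrier} is a Lipschitz graph $\Gamma\subset\TT\times I\subset\An$ over the angle $\alpha$ that is invariant under $S_1$ and $S_2$.

\begin{prop}\label{prop:alt}({\bf Drift in the absence of barriers}.)
If there is no barrier, then there is $p\in\cN$ with $\mu_--2\delta<\hm(p)<\mu_-$ that has the following property. Every point of its local unstable fiber is a limit of end points of forward orbit segments in $\cG$ that start in $\{\hm>\mu_+\}$. The symmetric statement, with the two ends of $I$ exchanged, holds as well.
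\begin{proof}
See section~\ref{proof:alt}.
\end{proof}
\end{prop}

\begin{prop}\label{prop:nocurve}({\bf No barrier for any $\eps$}.)
For a generic $B\in\cO$ there is no $\eps\in(0,\eps_0)$ for which a barrier exists.
\begin{proof}
See section~\ref{proof:nocurve}.
\end{proof}
\end{prop}

\subsection{Instability of the magnetic moment}

We write $\mu(t)$ for the function \eqref{def:mu} along a solution of \eqref{Newton}.

\begin{theorem}\label{thm:drift}({\bf Drift across a cell}.)
A generic $B\in\cX$ has the following property. Let $\cC$ be any nondegenerate cell of $B$, over $[\mu_-,\mu_+]$, and let $\eta>0$. Then for every sufficiently small $\eps>0$ there is a solution of \eqref{Newton} on an interval $[0,T]$ that stays within distance $\eta$ of $\cC$ and satisfies
$$
 |\mu(0)-\mu_+|<\eta\,,\qquad\quad |\mu(T)-\mu_-|<\eta\,.
$$
Another such solution goes from $\mu_-$ to $\mu_+$.
\begin{proof}
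Fix $\eta$ and consider the set of all quadruples $(B,\cC,\mu_-,\mu_+)$ as in the statement. Give it the topology induced by $C^\infty(\Omega)$, the Hausdorff distance and $\RR^2$. It is a separable metrizable space.

Apply Propositions~\ref{prop:maps}--\ref{prop:nocurve} to one quadruple, with $\delta$ small and $\cV$ thin. Since $\tau^\eps=\mathrm{id}+O(\eps)$ and $\hm=\mu+O(\eps)$, we obtain the required solutions with tolerance $\eta/2$ for all $B\in\cO$ outside a meagre set. The same solutions serve, with tolerance $\eta$, for all quadruples in a neighborhood of the given one. Countably many such neighborhoods cover the space. We take the union of the corresponding meagre sets, and then the union over $\eta=1,\frac12,\frac13,\ldots$
\end{proof}
\end{theorem}

\begin{theorem}\label{thm:generic}({\bf The magnetic moment is not a perpetual invariant}.)
A generic mirror field in $\cX$ has a throat with the following property. For every neighborhood of its segment there are $\Delta>0$ and $\eps_0>0$ such that, for all $0<\eps<\eps_0$, some solution of \eqref{Newton} stays in that neighborhood on an interval $[0,T]$ and satisfies
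$$
 |\mu(T)-\mu(0)|\ge\Delta\,.
$$
\begin{proof}
By Lemma~\ref{lem:throat} below, an open and dense set of mirror fields has a throat whose segment is approximated by nondegenerate cells. Apply Theorem~\ref{thm:drift}.
\end{proof}
\end{theorem}

The last result concerns a flux tube $\cD$ closed by two end discs. Put
$$
 \mu_{\rm c}=\frac1{2\min|B|}\,,
$$
where the minimum is taken over the end discs. A particle can be at an end disc only if $\mu\le\mu_{\rm c}$. Thus adiabatic theory confines all particles with $\mu>\mu_{\rm c}$.

\begin{theorem}\label{thm:loss}({\bf Particle loss}.)
Let $\Omega$ contain the interval $[-1,1]$ of the $z$-axis. There are an axially symmetric polynomial vacuum field $B^0$, a flux tube $\cD$ of $B^0$ with end discs in the planes $z=\pm1$, and $\Delta>0$ with the following property. Every neighborhood of $B^0$ in $\cX$ contains a nonempty open set in which, for generic $B$ and all sufficiently small $\eps$, some particle starts in $\cD$ with $\mu\ge\mu_{\rm c}+\Delta$ and leaves $\cD$ through an end disc.
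\begin{proof}
See section~\ref{sec:leak}.
\end{proof}
\end{theorem}

\section{Nondegenerate cells and a leaking trap}\label{sec:traps}

\subsection{Cells near a throat}

Let $x_0$ be a throat and $\mu_0=m(x_0)$. By the Morse lemma, the flux $\Phi(\mu)$ through the small discs bounded by $C_\mu$ is smooth up to $\mu=\mu_0$. When the field is varied, $x_0$ and $\mu_0$ denote their continuations.

\begin{lemma}\label{lem:throat}
\begin{enumerate}[(a)]
 \item If $dJ(x_0)\ne0$ and $\Phi''(\mu_0)\neq0$, then all sufficiently small annuli around $x_0$ bounded by level curves of $h$ define nondegenerate cells.
 \item There is a harmonic polynomial $H$ such that adding $\lambda\nabla H$ to $B$ changes $\Phi''(\mu_0)$ by a nonzero multiple of $\lambda$.
 \item If $dJ(x_0)=0$, there is a harmonic polynomial $H$ such that, for $B+\lambda\nabla H$, we have $\pa_\lambda\,dJ(x_0)\neq0$ at $\lambda=0$.
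\end{enumerate}
\end{lemma}

\begin{proof}
(a) The segment of $x_0$ is embedded, so nearby segments are disjoint. In Morse coordinates the curves $C_\mu$ are concentric circles. A function with nonzero differential at the center has exactly two critical points on each small circle, and both are nondegenerate.

(b) Take $x_0=0$ and $b(0)=e_3$. Write $\Sigma$ as a graph over $y=(x_1,x_2)$, so that $h=h_0+Q(y)+O(|y|^3)$ with $Q$ positive definite. Let $H=O(|x|^5)$ be a harmonic polynomial whose quintic part $H_5$ satisfies $\pa_3H_5=Q^2$ on the tangent plane of $\Sigma$. It exists because a quartic on a plane extends to a harmonic quartic, and $\pa_3$ maps the harmonic quintics onto the harmonic quartics.

The perturbation changes $|B|$ by $\lambda\pa_3H_5+O(|x|^5)$. It changes the graph and the flux density by $O(|y|^3)$. On $\Sigma$ we have $\pa_3|B|=(e_3-b)\cdot\nabla|B|=O(|y|^2)$, so $h$ changes by $\lambda Q^2+O(|y|^5)$. The flux through $\{h\le h_0+e\}$ is $\kappa e+O(e^2)$ with $\kappa\ne0$, and it changes by $-\lambda\kappa e^2+o(e^2)$. This proves (b).

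(c) Let $C$ be the segment of $x_0$ and $\ell$ its length. Fix a nonzero direction $\pa_y$ tangent to $\Sigma$ at $x_0$. The expression $\cL(H)=\pa_\lambda\pa_yJ(x_0)$ is defined for every smooth function $H$, and $\cL$ is a distribution supported on $C$. Let $k$ be its order.

Suppose that $\cL$ vanishes on harmonic polynomials. By (R5) it vanishes on all functions harmonic near $C$. It then also vanishes on every $H$ for which $\Delta H$ vanishes to order $k+2$ on $C$. Indeed, let $\chi_\rho$ be a cutoff to the $\rho$-neighborhood of $C$ and let $E(x)=1/(4\pi|x|)$. The function $H+E*(\chi_\rho\Delta H)$ is harmonic near $C$ and tends to $H$ in $C^k$ as $\rho\to0$.

We now construct such an $H$ with $\cL(H)\ne0$. Let $\xi(s)=\pa_yx(x_0,s)$. Its component $\xi_\perp$ normal to $C$ has no zeros. Let $g(s)=g_0((\ell-s)/d)$, where $g_0\ge0$ is a nonzero bump function supported in $(1,2)$ and $d$ is small. In tubular coordinates $(s,n)$ start from $g(s)\,\xi_\perp(s)\cdot n$. Add successively terms homogeneous in $n$ of degrees $2,3,\ldots$, with the same support in $s$, to make $\Delta H$ vanish to the required order. This is possible because the Laplacian in $n$ is onto on polynomials. On $C$ we have $\nabla H=g\,\xi_\perp$ and $\nabla^2H=O(1/d)$.

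All variations vanish for $s<\ell-2d$. On the remaining interval, the variational equations of the field line show that $\pa_\lambda x$, $\pa_s\pa_\lambda x$ and $\pa_\lambda\xi$ are bounded uniformly in $d$. Also $\pa_\lambda|B|=b\cdot\nabla H$, which vanishes on $C$. Therefore
$$
 U_\lambda=O(1)\,,\qquad U_{\lambda s}=O(1)\,,\qquad U_{\lambda y}=-g'\,|\xi_\perp|^2/h+O(1)\,.
$$
We differentiate $\pa_\lambda J=\int U_\lambda U^{-1/2}ds$ in $y$, using $U$ as the variable of integration. This gives
\begin{align*}
 \cL(H)&=\int_{\ell-2d}^{\ell}\Big[U_{\lambda y}-\Big(\frac{U_yU_\lambda}{U_s}\Big)_s\Big]\frac{ds}{\sqrt U}
 =\frac1h\int g\,\Big(\frac{|\xi_\perp|^2}{\sqrt U}\Big)_s\,ds+O(\sqrt d)\,.
\end{align*}
Since $U$ has a simple zero at $\ell$, the last integral is of exact order $d^{-1/2}$. Hence $\cL(H)\ne0$ for small $d$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loss}}\label{sec:leak}

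Every polynomial $\beta(z)$ is the on-axis strength of an axially symmetric polynomial vacuum field. Where $\beta>0$, at distance $\rho$ from the axis,
$$
 |B|=\beta-\frac{\rho^2}4\beta''+\frac{\rho^2}{8\beta}(\beta')^2+O(\rho^4)\,.
$$
Choose $\beta>0$ on $[-1,1]$ with nondegenerate maxima at $-1$ and $0$, with one further critical point in each of $(-1,0)$ and $(0,1]$, both nondegenerate minima, and with
$$
 \beta(-1)=\beta(0)=1<\beta(1)\,,\qquad\quad |\beta''(-1)|<|\beta''(0)|\,.
$$
The origin is a throat. By the proof of Lemma~\ref{lem:throat}(b), adding a small multiple of $z^4(z+1)^3$ to $\beta$ achieves $\Phi''(\mu_0)\neq0$. Choose $H$ for this field as in Lemma~\ref{lem:throat}(c).

Label the field lines by the flux $f$ that they enclose when rotated about the axis. The maximum of $|B|$ near $z=j$, for $j=0,-1$, has height
$$
 h_j(f)=\beta(j)+\frac{|\beta''(j)|}{4\pi\beta(j)}\,f+O(f^2)\,.
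$$
Now add $\iota z^6(7+6z)$ to $\beta$, with $\iota>0$ small, and call the resulting field $B^0$. This raises $\beta(-1)$ by $\iota$. Hence there are $0<f_1<f_2=O(\iota)$ such that
\be\label{heights}
 h_0(f_1)<h_{-1}(0)\,,\qquad\quad h_0(f)>h_{-1}(f)\quad\text{for }f_2\le f\le2f_2\,.
\ee
Let $\cD$ be the tube $f<3f_2$, $|z|<1$. The minimum of $|B^0|$ on its end discs is $h_{-1}(0)$.

For $B^0+\lambda\nabla H$ choose Morse coordinates for $h$ at the throat that are smooth in $(\lambda,\iota)$ and rotationally symmetric at $\lambda=0$. In these coordinates $J=J_0(|y|^2)+\lambda J_1(y,\lambda)$, and $dJ_1$ is bounded away from zero near the center, uniformly for small $\iota$ and $\lambda$. Fix $\iota$ small. For all small $\lambda\neq0$ the cell over
$$
 [\mu_-,\mu_+]=\big[1/(2h_0(f_2)),\,1/(2h_0(f_1))\big]
$$
is then nondegenerate. Apply Propositions~\ref{prop:maps}--\ref{prop:nocurve} to it, with $\delta$ and $\cO$ small and $\cV\subset\cD$.

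By the first inequality in \eqref{heights}, the resulting trajectories start with $\mu\geq\mu_{\rm c}+\Delta$, where $\Delta>0$ is independent of small $\lambda$ and $\eps$. By Proposition~\ref{prop:alt} we may let them end near a point of the unstable fiber at a fixed distance from $\cN$, on the side $s<0$. This point is $o(1)$-close to the outgoing separatrix $u=-\sqrt{U}$ of the limit motion \eqref{limit}. By the second inequality in \eqref{heights}, which persists under the small perturbation, $U$ stays positive on this field line until it has crossed the plane $z=-1$. The limit orbit reaches that plane in bounded time. Proposition~\ref{prop:VA}, applied on $\cD$, shows that the trajectory follows it when $\eps$ is small. \qed

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:VA}}\label{proof:VA}

We start from $\gamma=A+\eps(u\,b+v_\perp c)\cdot dx$. By Cartan's formula, a substitution $x\mapsto x+X(x,u,\theta)$ changes $A$ by an exact form plus
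\be\label{homotopy}
 \int_0^1\big(B(x+tX)\times X\big)\cdot d(x+tX)\,dt\,.
\ee
We always use this expression, so the potential enters neither the generators nor the remainder.

First take $X=\eps\varrho$ with $\varrho=v_\perp\,b\times c/|B|$. Since $B\times\varrho=-v_\perp c$, the term $\eps v_\perp c\cdot dx$ cancels. The coefficient of $\eps^2d\theta$ becomes
$$
 \big(1-\tfrac12\big)\,v_\perp c\cdot\pa_\theta\varrho=\frac{v_\perp^2}{2|B|}=\mu\,.
$$

Suppose that for some $n\geq2$ we have reached
$$
 \gamma\sim A+\eps\,u\,b+\eps^2\mu_n\,d\theta+\eps^n\zeta+O(\eps^{n+1})\,,
$$
where $\mu_n$ is independent of $\theta$ and $\mu_2=0$. Decompose
$$
 \zeta=\zeta_\perp\cdot dx+\zeta_\parallel\,b\cdot dx+\zeta_u\,du+\zeta_\theta\,d\theta\,,\qquad \zeta_\perp\cdot b=0\,.
$$
After subtracting the differential of a function periodic in $\theta$, we may assume that $\zeta_\theta$ is independent of $\theta$. Now substitute
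$$
 x\mapsto x+\eps^{n-1}\zeta_u\,b\,,\qquad\quad u\mapsto u-\eps^{n-1}\zeta_\parallel\,.
$$
Up to exact forms and $O(\eps^{n+1})$, the term $\eps ub$ changes by $\eps^n(-\zeta_\parallel b-\zeta_u\,du+u\zeta_u\,i_b\,db)$. By \eqref{homotopy} the change of $A$ is $O(\eps^{n+1})$ if $n\ge3$. If $n=2$, it is $\frac12\eps^2\zeta_u^2\,((b\cdot\nabla)B\times b)\cdot dx+O(\eps^3)$. The other terms change by $O(\eps^{n+1})$.

What is left at order $\eps^n$ is $\zeta_\theta\,d\theta+\zeta_\perp'\cdot dx$ with $\zeta_\perp'\cdot b=0$. The substitution $X=\eps^n\,b\times\zeta'_\perp/|B|$ removes the second term. This completes the inductive step, with $\mu_{n+1}=\mu_n+\eps^{n-2}\zeta_\theta$.

We stop at $n=N$ and put $\hm=\mu_N$. The construction involves finitely many differentiations, divisions by $|B|$ and integrations in $\theta$. Taylor's formula with integral remainder gives the assertions on $R$. \qed

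\subsection{Proof of Proposition \ref{prop:maps}}\label{proof:maps}

\subsubsection{The limit flow and the invariant manifold}

Put $a=\eps\alpha$. The truncated Lagrangian is $\overline\gamma=A+\eps(u\,b+\hm\,da)$. Define the vector field $Z$ by
\be\label{def:Z}
 i_Z\,(d^3r\wedge du\wedge da)=-\frac1{2\eps}\,d\tg\wedge d\tg\,,
\ee
and define $\overline Z$ in the same way from $\overline\gamma$. Because $dA\wedge dA=0$, the field $\overline Z=Z_0+\eps Z_1+\ldots$ is smooth at $\eps=0$. Evaluating $-dA\wedge(du\wedge b+d\mu\wedge da)$ shows that $Z_0$ is the guiding-center field
\be\label{limit}
 \dot y=0\,,\qquad \dot s=u\,,\qquad \dot u=-\mu\,\pa_s|B|\,,\qquad \dot a=|B|\,.
\ee
For small $\eps$ the fields $Z$ and $\overline Z$ span the kernels of $d\tg$ and $d\overline\gamma$, and $Z$ has the orientation of \eqref{Newton}. By Noether's theorem $\overline Z$ conserves $\hm$, and so does $Z$ outside $I_4$.

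Each derivative of $R$ in $a$ costs a factor $1/\eps$. Hence $Z-\overline Z=O(\eps^{N-k-3})$ in $C^k$. We take $k$ from (R1) with $n=20$, and choose $N$ so that this error is $O(\eps^{100})$. The exponents are generous and have no significance. All estimates below are uniform in a small neighborhood $\cO$ of $B_*$.

The manifold $\cN_0=\{s=u=0\}$ is invariant under $Z_0$ and normally hyperbolic, because $\pa_s^2|B|<0$. On it the flow is the shear $(y,a)\mapsto(y,a+h(y)t)$. Let $(\psi,m)$ be coordinates on the extended annulus $K$. Near $\cN_0$ we have $\mu=m+O(s^2+u^2)$, so $(s,u,\psi,\hm,a)$ are coordinates there.

Two modifications bring us into the setting of (R1). First, $Z$ has period $2\pi\eps$ in $a$. We regard it as a field on a covering circle whose length is a multiple of $2\pi\eps$ and tends to $2\pi$. By local uniqueness, the resulting objects are independent of the covering and descend to $\alpha\in\TT$. Second, we double the interval $I_6$, by replacing $\hm$ with a function on a circle that has range $I_6$ and two critical points. The fields lift, since their $\hm$-components vanish outside $I_4$. Then $\cN_0$ becomes a three-torus.

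Now (R1) provides $\cN$, $W^{s,u}$ and $\pi^{s,u}$ for both $\overline Z$ and $Z$. Those of $\overline Z$ are $C^{20}$ in $\eps$ down to $\eps=0$, and they are invariant under translations of $a$. Those of $Z$ differ from them by $O(\eps^{100})$ in $C^{19}$. To see this, apply the parameter statement of (R1) to $\overline Z+\nu\,\eps^{-100}(Z-\overline Z)$ for $0\le\nu\le\eps^{100}$.

\subsubsection{The twist}

On $K$ we have $dA=f_0\,dm\wedge d\psi$, where $f_0\neq0$ and $\int f_0\,d\psi=\pm\Phi'(m)$. On the invariant manifold of $\overline Z$, the coordinates $r$ and $u$ are independent of $a$ and $O(\eps)$-close to their values on $\cN_0$. There
$$
 d\overline\gamma=d\hm\wedge\big(f_\eps(\psi,\hm)\,d\psi+\eps\,da\big)\,,\qquad\quad f_\eps=f_0+O(\eps)\,.
$$
The orbits therefore satisfy $da/d\psi=-f_\eps/\eps$. Since $\dot a=h+O(\eps)$, the drift velocity $\dot\psi$ has exact order $\eps$. The same holds for $Z$. So $\An$ is a global section, on which $d\tg=\eps(1+o(1))\,d\hm\wedge da$.

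For $Z$, the expressions for $da/d\psi$ and $d\hm/d\psi$ acquire errors $O(\eps^{98})$. Replace $a$ by $a+\eps^{-1}\int_0^\psi f_\eps\,d\psi$. This removes the main term and costs one power of $\eps$ for each derivative. Integrating over one turn and returning to $\alpha$, we get
$$
 F(\alpha,\hm)=\big(\alpha+\eps^{-2}\nu_\eps(\hm),\,\hm\big)+O(\eps^4)\,,\qquad\quad \nu_\eps=\pm\Phi'+O(\eps)\,,
$$
in $C^{15}$. By condition (i), $F$ is a twist map. It preserves $d\tg$ and both boundary circles, so every essential curve meets its image. After the rescaling $\hm=\mu_*+\eps^2z$, (R2) gives an invariant curve near any prescribed interior level $\mu_*$. This proves (a).

\subsubsection{Homoclinic orbits}

The function $G=\mu-m(y)$ is a first integral of $Z_0$, and $dG=0$ on $\cN_0$. The set $\{G=0,\ s>0\}$ consists of the homoclinic loops $u^2=U(y,s)$. Each crosses the section $\Pi=\{u=0,\ s\text{ near }\ell(y)\}$ once, transversally. On $\Pi$ we use the coordinates $(y,a,G)$. The continuations of $W^u$ and $W^s$ first meet $\Pi$ in graphs $G=G^u(y,a)$ and $G=G^s(y,a)$.

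Consider $\overline Z$ first. Let $z_\eps(t)$ be a family of orbits in either manifold. At $\eps=0$, the time derivative of $dG(\pa_\eps z_\eps)$ is $dG(Z_1)$. Moreover $dG(\pa_\eps z_\eps)$ tends to zero as the orbit approaches $\cN_0$. This gives Melnikov's formula
$$
 G^u-G^s=\eps\int_{-\infty}^\infty dG(Z_1)\,dt+O(\eps^2)\,,
$$
with the integral taken along the loop over $y$.

Write $\hm=\mu+\eps\mu^{(1)}+\ldots$ Conservation of $\hm$ gives $d\mu(Z_1)=-d\mu^{(1)}(Z_0)$. This integrates to zero, since $\mu^{(1)}$ is independent of $a$.

To compute $dm(Z_1)$, let $Y$ be the vector field on $K$ with $i_Y\,dA=dm$. It is tangent to the circles $C_\mu$ and has no zeros. Let $\widehat Y$ be the corresponding variation of the homoclinic loop, so that $d\mu(\widehat Y)=0$. The terms of order $\eps$ in $i_{\overline Z}\,d\overline\gamma=0$ are
$$
 i_{Z_1}dA+i_{Z_0}\,d(u\,b+\mu\,da)=0\,.
$$
We evaluate this on $\widehat Y$. Since $dA$ is pulled back from $K$ along the field lines, we obtain $dm(Z_1)=d(ub)(Z_0,\widehat Y)$. As $J$ is the integral of $ub$ over the loop,
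$$
 \int dG(Z_1)\,dt=\int d(ub)(\widehat Y,Z_0)\,dt=dJ(Y)\,.
$$

Consequently $(G^u-G^s)/\eps=dJ(Y)+O(\eps)$ in $C^{17}$, for $\overline Z$ and also for $Z$. By condition (ii), $dJ(Y)$ has simple zeros at $y_1(m)$ and $y_2(m)$. The implicit function theorem yields two disjoint surfaces $P_1,P_2\subset\Pi$ of transverse homoclinic points. They are graphs over $(m,a)$, close to $\{y=y_i(m)\}$.

\subsubsection{The maps $S_i$}

Fix $T_0$ such that $\vphi^{-T_0}P_i\subset W^u$ and $\vphi^{T_0}P_i\subset W^s$. Define
$$
 \varpi_i^-=\pi^u\circ\vphi^{-T_0}\,,\qquad\quad \varpi_i^+=\pi^s\circ\vphi^{T_0}\,,\qquad\quad \varpi_i^\pm:P_i\to\cN\,.
$$
In the limit $\eps=0$ these maps preserve $y$ and shift $a$ by a function of $m$. So they are embeddings, and their images are graphs $\psi=\psi_i^\pm(\hm,a)$. For $\overline Z$ the functions $\psi_i^\pm$ are independent of $a$. Hence for $Z$ we have $\pa_a\psi_i^\pm=O(\eps^{90})$.

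Since $\dot\psi$ has exact order $\eps$ and $d\hm(Z)=O(\eps^{100})$ on $\cN$, both graphs are transverse to the flow. The flow carries them diffeomorphically to $\An$. We fix real lifts of $\psi_i^\pm$ to specify the flow segments. Thus $p\in\An$ determines a point $q\in P_i$, and $e_i(p)$ is the path
$$
 p\ \to\ \varpi_i^-(q)\ \to\ \vphi^{-T_0}q\ \to\ \vphi^{T_0}q\ \to\ \varpi_i^+(q)\ \to\ S_ip\,.
$$

The homoclinic orbit meets $\Pi$ only at $q$, so it determines $(i,p)$. The tangent space of the intersection of the stable and unstable manifolds at $\vphi^{-T_0}q$ is spanned by $Z$ and the tangent space of $\vphi^{-T_0}P_i$. We have just seen that $d\pi^u$ is injective on it. Therefore the unstable fiber is transverse to the stable manifold. The flow of $\overline Z$ conserves $\hm$, which is thus constant along the corresponding paths. For $Z$ its variation is $o(1)$. This proves (b).

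Outside $I_4$ the map $S_i$ rotates each circle $\hm=\mathrm{const}$. It is thus a diffeomorphism of $\An$ isotopic to the identity. Let $\xi$ be tangent to a stable fiber and $\xi'$ tangent to $W^s$. By invariance and (R1),
$$
 d\tg(\xi,\xi')=d\tg(D\vphi^t\xi,D\vphi^t\xi')=O(e^{-ct/2})\to0\,.
$$
The same holds for unstable fibers, and $i_Z\,d\tg=0$. So $d\tg$ vanishes on the surface swept out by $e_i(p)$ when $p$ moves along a curve. Stokes' theorem gives \eqref{exact}. Finally, (d) follows from (R1) and the implicit function theorem. \qed

\subsection{Proof of Proposition \ref{prop:alt}}\label{proof:alt}

Let $\cU$ be the set of points reached from $\cG\cap\{\hm>\mu_+\}$ by forward orbit segments in $\cG$. It is open. Let $\cN'\subset\cN$ be the open region between the two invariant tori generated by the curves of Proposition~\ref{prop:maps}(a). It contains $\{\hm\in I_1\}$ and lies in $\{\hm\in\operatorname{int}I_2\}$. Put
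$$
 X=\{p\in\cN':\ \text{the local stable fiber of $p$ meets }\cU\}\,.
$$
This set is open and forward invariant. The flow on $\cN$ preserves the finite volume whose contraction with $Z$ is $d\tg$. Hence points recurrent under $\vphi^1$ are dense in $X$, and $\overline X$ is invariant in both time directions.

\begin{lemma}\label{lem:lambda}
Let $p\in\overline X$. Every neighborhood of the local unstable fiber of $p$ contains a curve in $\cU$ that runs along the whole fiber, from one end to the other.
\begin{proof}
The assertion is closed in $p$, so we may take $p\in X$ recurrent. Choose $C^2$ coordinates $(\xi_u,\xi_s,p)$ near $\cN$, with $|\xi_u|,|\xi_s|\le d$, in which $W^u=\{\xi_s=0\}$, $W^s=\{\xi_u=0\}$, and both fibrations are given by $p$. The time-one map satisfies
$$
 |\xi_u'|\ge e^c|\xi_u|\,,\qquad |\xi_s'|\le e^{-c}|\xi_s|\,,\qquad p'=\vphi^1p+O(|\xi_u\xi_s|)\,.
$$
The set $\cU$ contains a short segment in the $\xi_u$-direction through a point $(0,\xi_s,p)$. For large $n$, a subsegment is mapped by $\vphi^n$, without leaving the chart, onto a curve joining $\xi_u=-d$ to $\xi_u=d$.

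At each of the $n$ steps we have $|\xi_u\xi_s|\le d^2e^{-cn}$. By (R1) the accumulated error in $p$ is $O(e^{-cn/2})$. So these orbits stay in $\cG$, and the curve lies within $O(e^{-cn/2})$ of the unstable fiber of $\vphi^np$. Now let $n\to\infty$ along the recurrence times.
\end{proof}
\end{lemma}

By the lemma it suffices to find a point of $X$ with $\hm<\mu_-$. Suppose that there is none. Let $D\subset\An$ be the closure of the open set $(X\cap\An)\cup\{\hm>\mu_+\}$. Forward invariance gives $\overline X\cap\An=\overline{X\cap\An}$.

We claim that $F$, $S_1$ and $S_2$ map $D$ into itself. For points with $\hm\ge\mu_++\delta/2$ this is clear. Any other point $p\in D$ lies in $\overline X$, and so does $Fp$. Let $q\in P_i$ be the homoclinic point of $e_i(p)$. Then $\varpi_i^-(q)\in\overline X$. Its unstable fiber crosses the stable manifold transversally at $\vphi^{-T_0}q$. By Lemma~\ref{lem:lambda}, $\cU$ meets the stable manifold arbitrarily near that point. Flowing for the time $2T_0$ gives $\varpi_i^+(q)\in\overline X$, and hence $S_ip\in D$.

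The three maps preserve area and $D$ is the closure of an open set. They therefore map $D$ onto itself. Let $V'$ be the component of $\An\setminus D$ that contains $\{\hm<\mu_-\}$. Let $V$ be the component of $\An\setminus\overline{V'}$ that contains $\{\hm>\mu_+\}$. Both are invariant under the three maps. The set $V$ is connected, has connected complement and equals the interior of its closure. By (R3) its frontier is a Lipschitz graph. This graph is a barrier, contrary to the hypothesis. The symmetric statement is proved in the same way. \qed

\subsection{Proof of Proposition \ref{prop:nocurve}}\label{proof:nocurve}

The proof has three parts. We first show that a barrier forces two relations between actions. We then show that the two relations can be varied independently by vacuum perturbations. Finally Sard's theorem excludes them for all $\eps$ at once.

\subsubsection{Relations between actions}

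Given two homeomorphisms $s_1,s_2$ of a circle, form the graph whose vertices are the points of the circle, with an oriented edge from $p$ to $s_ip$ for each pair $(i,p)$. A closed path defines a \emph{cycle}, namely the signed sum of its edges.

\begin{lemma}\label{lem:cycles}
If $s_1$ and $s_2$ preserve orientation, the cycles span an infinite-dimensional space.
\begin{proof}
Suppose not. Then all but finitely many components of the graph are trees, and each remaining component is a finite graph with trees attached. So there is a finite set $Q$ that contains all vertices of all cyclically reduced closed paths.

Let $n=|Q|!$ and $g_i=s_i^n$. If $p$ and its first $n$ images under $s_i$, or under $s_i^{-1}$, lie in $Q$, then $p$ has period at most $|Q|$ and $g_ip=p$.

The common fixed points of $g_1$ and $g_2$ lie in $Q$. Let $L$ be a component of the complement of the set of these points. It is an open interval or the whole circle, and it is invariant under $g_1$ and $g_2$. Let the free group on two letters act on $L$ through $g_1,g_2$. Its commutator subgroup is not abelian. By (R4), some nontrivial word in that subgroup fixes a point $p\in L$.

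After conjugation we may assume that the word is cyclically reduced. It contains both letters, because its exponent sums vanish. Written in $s_1,s_2$, it defines a cyclically reduced closed path, which lies in $Q$. Hence each letter $g_i^{\pm1}$ fixes the point to which it is applied. Thus $g_1p=g_2p=p$, contradicting $p\in L$.
\end{proof}
\end{lemma}

Let $w$ be a word in $S_1^{\pm1},S_2^{\pm1}$, and let $p\in\An$ be near a fixed point of $w$. Concatenate the paths $e_i$, or their reverses, from $p$ to $w(p)$. Close the resulting path by the short coordinate segment in $\An$ from $w(p)$ to $p$. Denote the integral of $\tg$ over this loop by $W_w(p)$. By \eqref{exact} only the closing segment contributes to its differential, and therefore
\be\label{critical}
 w(p)=p\quad\Longrightarrow\quad d_pW_w=0\,.
\ee

Now let $\Gamma$ be a barrier. Parametrize its lift by $\alpha\in\RR$, and let $s_i$ be lifts of $S_i|_\Gamma$. Let $\Theta$ be a primitive of $\tg$ along the lift, so that $\Theta(\alpha+2\pi)=\Theta(\alpha)+c_0$. Integrating \eqref{exact} along the Lipschitz curve $\Gamma$ gives
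$$
 \sigma_i(\alpha)=\Theta(s_i\alpha)-\Theta(\alpha)+c_i
$$
with constants $c_1,c_2$. Consequently, if $p\in\Gamma$ is fixed by $w$, then
\be\label{additive}
 W_w(p)=n_0c_0+n_1c_1+n_2c_2\,.
\ee
Here $n_0$ is the winding number of the lifted path, and $n_1,n_2$ are the exponent sums of $w$.

By Lemma~\ref{lem:cycles} there are five closed paths $(w_j,p_j)$ on $\Gamma$ with linearly independent cycles $z_j$. The five vectors $(n_0,n_1,n_2)\in\mathbb Z^3$ satisfy two independent integer relations $l^1,l^2\in\mathbb Z^5$. Define
\be\label{def:Psi}
 \Psi^\nu(p_1,\ldots,p_5)=\sum_{j=1}^5l_j^\nu\,W_{w_j}(p_j)\,,\qquad\nu=1,2\,.
\ee
By \eqref{critical} and \eqref{additive}, at the chosen points
\be\label{relations}
 \Psi=0\,,\qquad\quad d_p\Psi=0\,.
\ee
Moreover, the cycles $z^\nu=\sum_jl_j^\nu z_j$ are linearly independent.

\subsubsection{Variation of the field}

\begin{lemma}\label{lem:flux}
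In this situation there are harmonic polynomials $H_1,H_2$ with rational coefficients such that, for the family $B+\lambda_1\nabla H_1+\lambda_2\nabla H_2$, we have $\det\pa_\lambda\Psi\neq0$ at $\lambda=0$.
\end{lemma}

\begin{proof}
We keep $\eps$ fixed. All our loops lie in $\cG$. We map them to the original phase space by $\tau^\eps$ and compute their actions with $\gamma$.

\emph{Step 1: the first variation.} Replace $A$ by $A+\lambda A'$ with $A'$ smooth. For a family of paths $k_\lambda$ put
$$
 \mathcal I(k)=\int_k\big(A'+i_{\pa_\lambda k}\,d\gamma\big)\qquad\text{at }\lambda=0\,.
$$
For a closed loop this is the derivative of the action. The closing segment has length zero at $\lambda=0$ and contributes nothing. On an orbit segment $\mathcal I(k)=\int_kA'$.

Let $k$ be an arc of a stable fiber from $z$ to $\pi^sz$. The surface $\{\vphi^tk:0\le t\le T\}$ is tangent to the flow, so its boundary has action zero for every $\lambda$. The arc $\vphi^Tk$ has length $O(e^{-cT})$ and its $\lambda$-derivative is $O(e^{cT/2})$. Hence $\mathcal I(\vphi^Tk)\to0$, and
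$$
 \mathcal I(k)=\int_0^\infty\Big(A'(x)\cdot\dot x\,\big|_{\vphi^tz}-A'(x)\cdot\dot x\,\big|_{\vphi^t\pi^sz}\Big)\,dt\,.
$$
The integrand decays exponentially. Unstable fibers are treated in the same way.

Let $\cT\subset\RR^3$ be a closed solid torus, obtained by slightly thickening the extended annulus $K$. We choose it and the local manifolds so that $\cT$ contains the positions of all points of $W^s\cup W^u$ in $\cG$, but none of the turning points $\Pi$. We have shown that
$$
 \pa_\lambda\Psi^\nu=\langle\,\jmath^\nu,A'\,\rangle\,,
$$
where $\jmath^\nu$ is a compactly supported vector distribution on $\RR^3$. Outside $\cT$ it is a sum of line currents. These flow along the spatial projections of the homoclinic segments of the edges of $z^\nu$, and their strengths are the coefficients of $z^\nu$. Since a gradient $A'$ changes neither the field nor the action of a closed loop, $\operatorname{div}\jmath^\nu=0$.

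\emph{Step 2: the line currents do not cancel.} The finitely many projected segments have only finitely many intersections and self-intersections. Indeed, at an accumulation point two branches would have the same tangent line and the same curvature vector $v\times B/\eps$. If their velocities were equal, they would be the same branch of the same orbit, by Proposition~\ref{prop:maps}(b). If their velocities were opposite, then $v\times B=0$, which is impossible because $\mu>0$.

Let $\jmath$ be a nontrivial real combination of $\jmath^1$ and $\jmath^2$. The same combination of $z^1$ and $z^2$ contains an edge with a coefficient $\kappa\neq0$. Its segment leaves $\cT$. So there is a small ball outside $\cT$ in which $\jmath$ is a current of strength $\kappa$ along a single arc.

\emph{Step 3: Amp\`ere's law.} Suppose that $\jmath$ annihilates the vector potentials of $\nabla H$ for all harmonic polynomials $H$. Consider its Biot--Savart field $\mathcal B=\curl(E*\jmath)$, where $E(x)=1/(4\pi|x|)$. It satisfies $\curl\mathcal B=\jmath$ and is harmonic off the support of $\jmath$.

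For a fixed vector $e$ and large $|x|$, the number $e\cdot\mathcal B(x)$ is the pairing of $\jmath$ with the vector potential of a dipole at $x$. On a ball containing the support of $\jmath$, the field of this dipole is the gradient of a harmonic function. Its Taylor series consists of gradients of harmonic polynomials and converges with all derivatives. The potentials given by the Poincar\'e lemma converge too. Since $\operatorname{div}\jmath=0$, the choice of potential is irrelevant. Thus $\mathcal B(x)=0$ for large $|x|$.

The complement of the union of $\cT$ and finitely many smooth arcs is connected. By analyticity $\mathcal B$ vanishes there. But its circulation around the arc of Step 2 is $\pm\kappa\ne0$. This is a contradiction.

Hence $\jmath^1$ and $\jmath^2$ are linearly independent as functionals of $H$. The harmonic polynomials have a basis with rational coefficients, and we choose $H_1,H_2$ from it.
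\end{proof}

\subsubsection{All values of $\eps$ at once}

Fix words $w_1,\ldots,w_5$, vectors $l^1,l^2\in\mathbb Z^5$, rational harmonic polynomials $H_1,H_2$ and an integer $n\geq1$. There are countably many such choices. Let $\mathcal Z$ be the set of $B\in\cO$ for which there are $\eps\in[1/n,\eps_0-1/n]$ and $p=(p_1,\ldots,p_5)\in\An^5$ such that
\begin{itemize}
 \item $w_j(p_j)=p_j$, and all vertices of these five paths lie in $\TT\times I$;
 \item $\Psi=0$ and $|\det\pa_\lambda\Psi|\ge1/n$.
\end{itemize}
By \eqref{relations} and Lemma~\ref{lem:flux}, a field that has a barrier for some $\eps\in(0,\eps_0)$ belongs to one of the sets $\mathcal Z$. By compactness and Proposition~\ref{prop:maps}(d), each $\mathcal Z$ is closed in $\cO$. It remains to show that it has empty interior.

Fix $B\in\cO$ and consider the fields $B_\lambda=B+\lambda_1\nabla H_1+\lambda_2\nabla H_2$ that lie in $\cO$. Near a triple $(\lambda,\eps,p)$ satisfying the two conditions above, the equation $\Psi=0$ can be solved for $\lambda$. This gives a $C^{15}$ map
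$$
 (\eps,p)\mapsto\lambda(\eps,p)
$$
from an open subset of $\RR^{11}$ to $\RR^2$. At every triple that satisfies the conditions, \eqref{critical} gives $d_p\Psi=0$, and hence $d_p\lambda=0$. The map has rank at most one there, so $\lambda$ is a critical value.

Sard's theorem applies to maps $\RR^{11}\to\RR^2$ of class $C^{10}$. Countably many of these local maps cover all the triples. Thus $\{\lambda:B_\lambda\in\mathcal Z\}$ has measure zero, and $B$ is not an interior point of $\mathcal Z$. \qed

\section{Conclusion}\label{sec:concl}

We have shown that Arnold's theorem on the perpetual invariance of the magnetic moment does not extend to generic mirror fields. The negative answer is strong in three respects:
\begin{itemize}
 \item the change of $\mu$ is bounded below independently of $\eps$, and it can lead to the loss of the particle;
 \item a single field is unstable for every small $\eps$, with no exceptional values;
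 \item genericity holds within the analytic fields and within the vacuum fields.
\end{itemize}
Variational averaging supplies the twist and the homoclinic orbits. The drift itself lies beyond all orders of the expansion, and it is detected through exact identities between actions.

The theorems assert the existence of drifting trajectories. They give no upper bound on the drift time and no estimate of the measure of the drifting set, and they do not decide the question for a prescribed field. In analytic fields the time is at least exponentially long \cite{Neishtadt,BenettinSempio}. Our trajectories are marginally trapped at a local maximum of $|B|$ along the field lines. Diffusion of deeply trapped particles, for which the limit motion \eqref{limit} has no hyperbolicity, is not treated here.

\end{document}
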